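\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newenvironment{stmt}[1]{\par\medskip\refstepcounter{equation}\noindent
  {\bf (\theequation) #1.}\ \itshape}{\par\medskip}
\newcommand{\pf}{\noindent{\em Proof}. }
\newcommand{\fp}{\hfill$\Box$\par\medskip}
\newcommand{\re}[1]{{\bf (\ref{#1})}}
\newcommand{\head}[1]{\par\medskip\noindent{\bf #1.}}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Fock}{\mathcal F}
\newcommand{\al}{\alpha}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\Aut}{\operatorname{Aut}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent
{\LARGE\bf Algebraic torsion classes and their growth\smallskip\\
on generalized Kummer varieties}
\bigskip

{\small
\begin{quote}
\noindent {\em Abstract.}
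The Hilbert schemes of points on a K3 or abelian surface have
torsion-free cohomology, and so does the generalized Kummer fourfold.
It has been asked whether the same holds for every generalized Kummer
variety $K_n$, and for every compact hyperk\"ahler manifold.  We show
that it fails on a large scale, and that the failure is visible on
algebraic cycles.  For each prime $p$ dividing $n+1$, we write down
cycles on the Kummer variety of a product of elliptic curves whose
classes span a direct summand $(\Z/p)^r$ of the cohomology.  The rank
$r$ is a number of partitions, and for fixed $p$ it grows
exponentially in $\sqrt n$.  In particular, there are algebraic
torsion classes whenever $n+1$ is composite and at least~$8$.
\end{quote}
}

Beauville's two series of compact hyperk\"ahler manifolds \cite{beau}
have been studied side by side for over forty years.  The first
consists of the Hilbert schemes of points on a K3 surface.  The second
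consists of the {\em generalized Kummer varieties} $K_n(A)$, of
dimension $2n$, which parametrize the subschemes of length $n+1$ and
sum zero in an abelian surface $A$.  With rational coefficients, the
cohomology of both is well understood.  For the second series, the
Betti numbers are due to G\"ottsche-Soergel \cite{gs} and the ring
structure to Nieper-Wi{\ss}kirchen \cite{nw}.

With integer coefficients, much more is known about the first series.
Markman \cite{mar} proved that the Hilbert schemes of a K3 or abelian
surface have torsion-free cohomology, and Totaro \cite{tot} extended
this to any projective surface whose own cohomology is torsion-free.
Kapfer-Menet \cite{km,err} proved that $K_2(A)$ has no torsion either,
and asked what happens in higher dimensions.  Hartlieb-Verni
\cite[Question 1.1]{hv} pose the question for hyperk\"ahler manifolds
in general.  For the Kummer varieties they show that the torsion in
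$H^3$ is a $2$-group, and vanishes when $n$ is even.  Zou \cite{zou}
shows that the torsion in $H^4$ is killed by $n+1$.

The present paper looks instead near the middle degree, and finds a
great deal of torsion there.  Let $p$ be a prime dividing $n+1$, and
put $k = (n+1)/p - 1$.  Consider the partitions of $k$ in which every
part occurs fewer than $p$ times, and some part is greater than $1$
and prime to $p$.  To each of these we attach an algebraic cycle on
$K_n(E \times F)$, where $E$ and $F$ are elliptic curves.  Its
codimension is $n+l$, where $l$ is the number of parts.  We prove that
{\em the classes of these cycles have order $p$ and form a basis for a
direct summand of the integral cohomology}.  The summand is then
present on every manifold of the same deformation type, so both
questions have a negative answer.  Moreover, for fixed $p$ its rank is
eventually at least $e^{c\sqrt n}$, for some $c>0$.  This is the same
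kind of growth as that of the total Betti number.

The torsion comes from the action of $A[n+1]$ by translation.  On a
Kummer surface, the difference between the rational curve $E/{\pm 1}$
and one of its translates is one half of an integral combination of
exceptional curves: see Nikulin \cite{nik}.  Hassett-Tschinkel
\cite{hat} found a similar formula, with denominator $3$, for a
Lagrangian plane in the Kummer fourfold, and this is an ingredient in
the work of Kapfer-Menet.  Now take subschemes made of two clusters of
points, both of length divisible by $p$.  Such a division by $p$ can
be carried out in either cluster.  The two results agree after
multiplication by $p$, and our task is to show that they do not agree
beforehand.  The algebraic model is the familiar torsion element
$a \otimes b - b \otimes a$ in the tensor square of a non-principal
ideal.

We should be clear about what is not proved.  We obtain a summand of
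the torsion subgroup, not the whole of it.  We also obtain nothing
when $n+1$ is prime, or when $n=3$ or $5$.  Our smallest examples are
$K_7$, for $p=2$, and $K_8$, for $p=3$.

The paper runs as follows.  In \S\ref{fock} we recall the cohomology
of the Hilbert scheme, following Nakajima, Grojnowski, and Qin-Wang,
and find some divisible classes in it.  In \S\ref{cycles} we construct
the cycles and show that $p$ kills their classes.  The rest is devoted
to showing that they are independent.  In \S\ref{cong} we prove a
congruence on the Hilbert scheme, and in \S\ref{torus} we turn it into
an obstruction to the invariance of a homology class under
translation.  In \S\ref{calc} we evaluate the obstruction on our
cycles and arrive at the main result, Theorem \re{main}.

Homology and cohomology have integer coefficients unless others are
shown.  On a compact complex manifold we identify them by Poincar\'e
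duality.  Since the letter $p$ is reserved for a prime, the power sum
symmetric functions are denoted by $\pi_k$.

\section{The cohomology of the Hilbert scheme}
\label{fock}

\head{The sum map}
The varieties $K_n(A)$ for different $A$ are deformation equivalent,
so we take $A = E \times F$ once and for all.  Let $X_m = A^{[m]}$ be
the Hilbert scheme, let $s: X_m \to A$ be the sum map, and let
$i: Y_m \to X_m$ be the inclusion of its zero fiber.  Thus
$Y_m = K_{m-1}(A)$.  The group $A$ acts on $X_m$ by translation, and
$s(x+\xi) = mx + s(\xi)$.  Hence $s$ is a submersion, and $A[m]$ acts
on $Y_m$.

Let $B_k$ be the punctual Hilbert scheme, consisting of the subschemes
of length $k$ supported at the origin.  It is irreducible of dimension
$k-1$, by a theorem of Brian\c con \cite{bri}.

\head{The Fock algebra}
Let $\Fock = \bigoplus_{m \geq 0} H^*(X_m,\Q)$.  We will use the
following five facts about it.

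\begin{itemize}

\item The creation operators of Nakajima \cite{nak,lect} and
Grojnowski \cite{groj} identify $\Fock$ with the free supercommutative
algebra on symbols $q_k(x)$, where $k \geq 1$ and $q_k$ is linear in
$x \in H^*(A,\Q)$.  We write this product by juxtaposition.  It adds
the numbers of points, and should not be confused with the cup product
on $X_m$, which we write as $\cup$.

\item Let $\la = (\la_1,\dots,\la_h)$ be a sequence of positive
integers with sum $m$.  The map
$$\Phi_\la: H^*(A^h,\Q) \to H^*(X_m,\Q), \qquad
x_1 \otimes \cdots \otimes x_h \mapsto
q_{\la_1}(x_1) \cdots q_{\la_h}(x_h),$$
is induced by a correspondence $Z_\la \subset A^h \times X_m$
\cite{lect,dcm}.  This is the closure of the set of pairs consisting
of $h$ distinct points and a subscheme with length $\la_a$ at the
$a$th point.  Over the locus of distinct points, $Z_\la$ is the
trivial bundle with fiber $\prod B_{\la_a}$.

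\item The images of $\Phi_\la$ and $\Phi_{\la'}$ are orthogonal unless
$\la'$ is a rearrangement of $\la$.  For classes $c,c'$ of even
degree,
\begin{equation}
\label{pair}
\int_{X_m} \Phi_\la(c) \cup \Phi_\la(c') =
\prod_a (-1)^{\la_a - 1} \la_a
\sum_{\sigma \in \Aut \la} \int_{A^h} c \cup \sigma^* c',
\end{equation}
where $\Aut \la$ is the group of permutations fixing the sequence
$\la$.  This restates the Heisenberg relations, with the constant
computed by Ellingsrud-Str\o mme \cite{es}.

\item The groups $H^*(X_m)$ are torsion-free \cite{mar,tot}, so their
direct sum is a lattice $L \subset \Fock$.  It contains $q_k(x)$
whenever $x$ is integral, and it is a subring of $\Fock$.  This last
fact is due to Qin-Wang \cite[Proposition 3.5]{qw}.

\item If $C \subset A$ is a smooth curve, then the classes of the
subvarieties $C^{[k]} \subset X_k$ satisfy \cite[\S 9.3]{lect}
\begin{equation}
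\label{vertex}
\sum_{k \geq 0} \, [C^{[k]}] =
\exp \sum_{k \geq 1} \frac{(-1)^{k-1}}{k} \, q_k([C]).
\end{equation}

\end{itemize}

\head{Two derivations}
For $\al \in H^1(A)$, let $D_\al: \Fock \to \Fock$ be the cup product
with $s^*\al$.  Clearly it preserves $L$.

\begin{stmt}{Lemma}
\label{deriv}
The operator $D_\al$ is an odd derivation of $\Fock$, and
$D_\al \, q_k(x) = k \, q_k(\al \cup x)$.
\end{stmt}

\pf On $Z_\la$, the sum map agrees with the weighted sum
$\sum \la_a x_a$ of the $h$ points.  Let $\al^{(a)}$ denote the
pullback of $\al$ from the $a$th factor of $A^h$.  The projection
formula then gives
$$D_\al \Phi_\la(c) =
\Phi_\la \Bigl( \sum_a \la_a \, \al^{(a)} \cup c \Bigr),$$
which is the assertion. \fp

The next lemma shows that $D_\al$ is divisible by $k$ on a certain
integral class of $X_k$.  The statement about $q_k(1)$ is contained in
Qin-Wang \cite[Lemma 3.6]{qw}, and the case $k=2$ of the statement
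about $q_k(\al)$ appears in Kapfer-Menet \cite{km}.

\begin{stmt}{Lemma}
\label{div}
For all $k \geq 1$ and $\al \in H^1(A)$, the classes $q_k(\al)/k$ and
$q_k(1)/k$ lie in $L$.
\end{stmt}

\pf Let $e \in H_1(A)$.  On the cohomology of any space with an
$A$-action, define $T_e$ to be the pullback by the action followed by
the slant product with $e$.  This operator preserves integral classes,
and it is an odd derivation for the cup product.  On $H^*(A)$ it is
the contraction $\iota_e$.

The subvariety $Z_\la$ is invariant under the diagonal action of $A$,
so $T_e [Z_\la] = 0$.  Hence $T_e$ commutes with $\Phi_\la$.  It is
therefore also an odd derivation of the algebra $\Fock$, with
$T_e \, q_k(x) = q_k(\iota_e x)$.

Let $G$ be the series \re{vertex}.  Its terms lie in the ring $L$ and
its constant term is $1$, so the terms of $G^{-1}$ lie in $L$ too.
The same is then true of
$$G^{-1} \, T_e G =
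\sum_{k \geq 1} \frac{(-1)^{k-1}}{k} \, q_k(\iota_e [C]).$$
When $C$ is $E \times 0$ or $0 \times F$, the classes $\iota_e [C]$
run over $H^1(F)$ or $H^1(E)$ respectively.  This proves that
$q_k(\al)/k \in L$.  To get $q_k(1)/k$, apply $T_e$ once more, with
$\al(e) = 1$. \fp

\section{Cycles supported on elliptic curves}
\label{cycles}

Our cycles will consist of subschemes lying in several clusters, each
close to a curve $E \times t$.  We first describe a single cluster,
and then explain how to put clusters together.

\head{Symmetric functions}
Let $S = E \times \C$.  Let $M_k \subset S^{[k]}$ be the locus where
the second coordinates, counted with multiplicity, add up to zero.
Translation gives an isomorphism $S^{[k]} \cong M_k \times \C$, so
$M_k$ is smooth and has the same homology as $S^{[k]}$.  The sum of
the first coordinates is a submersion $M_k \to E$.

We need two kinds of homology classes on $M_k$.  The first is the
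class $\theta_k \in H_{2k-2}(M_k)$ of $B_k$.  The second is provided
by a theorem of Nakajima \cite[\S\S 3--4]{jack}.  The Hilbert scheme
$S^{[k]}$ is homotopy equivalent to the variety of subschemes
supported on $E \times 0$.  The components of this variety have
dimension $k$ and are indexed by the partitions of $k$, so their
classes form a basis of $H_{2k}(M_k)$.  Matching them with the
monomial symmetric functions gives an isomorphism $f \mapsto [f]$ from
the integral symmetric functions of degree $k$ to $H_{2k}(M_k)$.  The
theorem says that $[\pi_{\mu_1} \cdots \pi_{\mu_h}]$ is the class
produced by the corresponding creation operators.  That is, it is
represented by the subschemes having length $\mu_a$ at a variable
point of $E \times u_a$, where the $u_a \in \C$ are fixed and
distinct.

If $\xi$ and $\xi'$ range over bounded subsets of $M_k$ and $M_{k'}$,
and $R$ is large, then
\begin{equation}
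\label{jux}
(\xi,\xi') \mapsto \bigl((0,k'R) + \xi\bigr) \sqcup
\bigl((0,-kR) + \xi'\bigr)
\end{equation}
is a holomorphic map to $M_{k+k'}$.  Its effect on homology does not
depend on $R$.  It takes $[f] \times [f']$ to $[ff']$.  Indeed, this
is evident for products of power sums, and it follows in general
because $H_{2k+2k'}(M_{k+k'})$ is torsion-free.

\head{Placing the clusters}
Let $\la = (\la_1,\dots,\la_h)$ be a sequence of positive integers
with sum $m$, where $h \geq 2$.  Let $M_\la$ be the zero fiber of the
sum map $\prod M_{\la_a} \to E$, which is a smooth divisor.  Let
$$G_\la = \Bigl\{ t \in F^h \Bigm| \sum \la_a t_a = 0 \Bigr\}.$$
This group is in general disconnected.  Since the $\la_a$ are
positive, none of its components lies in a diagonal $t_a = t_{a'}$.
So in each component, the points with distinct coordinates form a
nonempty connected set.

Write $F$ as a quotient of $\C$, and suppose that $t \in G_\la$ has
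distinct coordinates.  Given $(\xi_a) \in M_\la$, transport $\xi_a$ to
$A$ by the map $(x,u) \mapsto (x, t_a + \varepsilon u)$, and take the
union.  On any compact subset of $M_\la$, this defines a map to $Y_m$
for small $\varepsilon > 0$.  Composing with the Gysin map of the
divisor $M_\la$, we get a homomorphism
$$J_t: H_d \Bigl( \prod M_{\la_a} \Bigr) \longrightarrow
H_{d-2}(M_\la) \longrightarrow H_{d-2}(Y_m).$$
By homotopy invariance it depends only on the component of $G_\la$
containing $t$.  We may therefore define $J_t$ for every
$t \in G_\la$.

\begin{stmt}{Lemma}
\label{split}
Let $f$ and $f'$ be symmetric functions of positive degrees $k$ and
$k'$, where $k+k' = \la_1$.  Then for any class $y$ on the remaining
factors,
$$J_{(t_1,t_2,\dots,t_h)}\bigl([ff'] \times y\bigr) =
J_{(t_1,t_1,t_2,\dots,t_h)}\bigl([f] \times [f'] \times y\bigr),$$
where the right-hand side refers to the sequence
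$(k,k',\la_2,\dots,\la_h)$.  The same holds in any other factor.
\end{stmt}

\pf The map \re{jux} commutes with the submersions to $E$, so it is
compatible with the Gysin maps.  Following it by placement at $t_1$
amounts to placing the two clusters at $t_1 + \varepsilon k' R$ and
$t_1 - \varepsilon k R$.  Letting $\varepsilon \to 0$ shows that the
resulting point lies in the same component as
$(t_1,t_1,t_2,\dots,t_h)$. \fp

From now on, fix $m$ and a prime $p$ dividing it.  Let $N$ be the
product of all the integers between $1$ and $m$ which are prime to
$p$.  Choose a primitive vector $\ell$ in the lattice
$H_1(F) \subset \C$, and let
\begin{equation}
\label{g}
g = N\ell/m \in F[m].
\end{equation}
This acts on $Y_m$ by translation.

\begin{stmt}{Lemma}
\label{fixed}
If some $\la_a$ is prime to $p$, then $g$ fixes every class in the
image of $J_t$.
\end{stmt}

\pf By construction $g_* J_t = J_{t + (g,\dots,g)}$.  So it suffices
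to show that $(g,\dots,g)$ lies in the identity component of $G_\la$.
Lift it to the vector $(N\ell/m, \dots, N\ell/m) \in \C^h$, and
subtract $N\ell/\la_a$ from the $a$th coordinate.  Since $\la_a$
divides $N$, the result is another lift.  Its weighted sum is zero, so
the segment joining it to the origin projects into $G_\la$. \fp

When all the $\la_a$ are divisible by $p$, this argument breaks down.
There is, however, a relation allowing one cluster to stand in for
another.

\begin{stmt}{Lemma}
\label{swap}
Suppose that $\la = (p, jp, \la_3, \dots, \la_h)$, and let
$y = \theta_{\la_3} \times \cdots \times \theta_{\la_h}$.  Then
$$j^2 \, J_t\bigl([\pi_p] \times \theta_{jp} \times y\bigr) =
J_t\bigl(\theta_p \times [\pi_{jp}] \times y\bigr).$$
\end{stmt}

\pf Let $H$ be the kernel of the weighted sum $A^h \to A$.  A point of
$H$ with distinct coordinates determines a copy of $\prod B_{\la_a}$
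in $Y_m$.  As before, its class depends only on the component of $H$
containing the point.

The cycle $[\pi_k]$ is a copy of $E \times B_k$, on which the sum map
to $E$ is multiplication by $k$.  Hence both sides of the equation are
sums of classes of the kind just described.  All the points which
occur have $F$-coordinates $t$.  On the left, their $E$-coordinates
are $(x,0,0,\dots,0)$ for $x \in E[p]$, each counted $j^2$ times.  On
the right, they are $(0,x',0,\dots,0)$ for $x' \in E[jp]$, each
counted once.

If $x = jx'$, then these two points differ by an element of the
connected subgroup $\{ (jw,-w,0,\dots,0) \mid w \in E \}$ of $H$.
Since each $x \in E[p]$ has $j^2$ preimages $x'$, the two sums
agree. \fp

\head{The torsion classes}
Call a partition $\ka$ of $m-p$ {\em admissible} if it satisfies the
following conditions.
\begin{itemize}
\item Every part is divisible by $p$.
\item Every part occurs fewer than $p$ times.
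\item Some part is of the form $jp$, where $j > 1$ is prime to $p$.
\end{itemize}
For each admissible $\ka$, choose such a $j$, and list the parts as
$(jp, \ka_2, \dots, \ka_l)$.  Put $\la = (p,jp,\ka_2,\dots,\ka_l)$ and
$y = \theta_{\ka_2} \times \cdots \times \theta_{\ka_l}$, and choose
any $t \in G_\la$.  Let $e_a$ be the $a$th elementary symmetric
function, and let $e_a^{(j)}$ be the same function of the $j$th powers
of the variables.  Define
\begin{equation}
\label{z}
z_\ka = j^2 \, J_t\bigl([e_p] \times \theta_{jp} \times y\bigr)
- J_t\bigl(\theta_p \times [e_p^{(j)}] \times y\bigr),
\qquad
\tau_\ka = g_* z_\ka - z_\ka.
\end{equation}
Both classes lie in $H_{2(m-1-l)}(Y_m)$.

\begin{stmt}{Proposition}
\label{killed}
The class $\tau_\ka$ is algebraic, and $p \, \tau_\ka = 0$.
\end{stmt}

\pf The functions $e_p$ and $e_p^{(j)}$ are monomial, so $[e_p]$ and
$[e_p^{(j)}]$ are the classes of compact subvarieties.  These are
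invariant under translation by $E$, so the products in \re{z} meet the
divisor $M_\la$ properly.  The placement maps are holomorphic.  Hence
$z_\ka$ is the class of a compact analytic cycle in the projective
variety $Y_m$, and this cycle is algebraic by Chow's theorem.

For the second statement, recall Newton's identity
$$p \, e_p^{(j)} = (-1)^{p-1} \pi_{jp}
+ \sum_{a=1}^{p-1} (-1)^{a-1} \pi_{ja} \, e_{p-a}^{(j)}.$$
Substitute this, together with the same identity for $j=1$, into
$p z_\ka$.  The two leading terms cancel by Lemma \re{swap}.  By Lemma
\re{split}, each remaining term lies in the image of some $J_{t'}$,
for a sequence having an entry $a$ or $ja$ with $0 < a < p$.  This
entry is prime to $p$, so $g$ fixes the term by Lemma \re{fixed}.
Therefore $g$ fixes $p z_\ka$. \fp

\section{A congruence on the Hilbert scheme}
\label{cong}

It remains to show that $g$ does not fix $z_\ka$ itself.  We cannot do
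this by evaluating an integral cohomology class on $\tau_\ka$, since
the answer would be zero.  What we use instead is a relation among the
cohomology classes of $X_m$ which holds only modulo $p$.

Let $\al_1,\al_2$ be a basis of $H^1(E)$, ordered so that
$\eta = \al_1 \cup \al_2$ has integral $1$.  Let $\al_3 \in H^1(F)$
satisfy $\al_3(\ell) = 1$.  Regard all of these as classes on $A$, and
write $D_1,D_2,D_3$ for the corresponding derivations.  Put
$$L' = pL + D_1 L + D_2 L.$$

\begin{stmt}{Lemma}
\label{v}
The class $v = q_1(\eta)^{p-1} q_1(1)$ satisfies $D_3 v \in L'$.
\end{stmt}

\pf Let $\Phi = \Phi_{(1,\dots,1)}: H^*(A^p) \to L$.  It is invariant
under permutations of the factors.  If
$\beta_r = \sum_a \al_r^{(a)}$, then
$D_r \Phi(c) = \Phi(\beta_r \cup c)$.

Let $\om_a$ be the product of the $\eta^{(a')}$ over all $a' \neq a$,
so that $v = \Phi(\om_p)$.  Exchanging the $a$th and $p$th factors in
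the $a$th term below, we find that
$$D_3 v = \sum_{a=1}^p \Phi\bigl(\al_3^{(a)} \cup \om_p\bigr)
= \Phi\Bigl(\al_3^{(p)} \cup \sum_{a=1}^p \om_a \Bigr).$$

The $\om_a$ are pulled back from $E^p$.  Let $P \subset E^p$ be the
kernel of the sum map.  Since $E^p \cong P \times E$, the kernel of
the restriction $H^*(E^p) \to H^*(P)$ is the ideal generated by
$\beta_1$ and $\beta_2$.  Forgetting any one coordinate gives an
isomorphism $P \to E^{p-1}$, so
\begin{equation}
\label{one}
\int_P \om_a = 1
\end{equation}
for every $a$.  Thus all the $\om_a$ have the same restriction to $P$,
and
$$\sum_{a=1}^p \om_a =
p \, \om_p + \beta_1 \cup c_1 + \beta_2 \cup c_2$$
for some integral classes $c_1$ and $c_2$.  Consequently
$$D_3 v = p \, \Phi\bigl(\al_3^{(p)} \cup \om_p\bigr)
- D_1 \Phi\bigl(\al_3^{(p)} \cup c_1\bigr)
- D_2 \Phi\bigl(\al_3^{(p)} \cup c_2\bigr),$$
which lies in $L'$. \fp

For an admissible partition $\ka$, define
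\begin{equation}
\label{V}
u_\ka = \prod_a \frac{q_{\ka_a}(1)}{\ka_a}, \qquad V_\ka = v \, u_\ka.
\end{equation}
By Lemma \re{div}, $V_\ka$ is an integral class on $X_m$.  It has
degree $2(m-1-l)$, where $l$ is the number of parts of $\ka$.

\begin{stmt}{Proposition}
\label{syz}
The class $D_3 V_\ka$ lies in $L'$.
\end{stmt}

\pf By Lemmas \re{deriv} and \re{div},
$$D_r \bigl( q_k(1)/k \bigr) = q_k(\al_r) \in kL$$
for $r = 1,2,3$.  Every part of $\ka$ is divisible by $p$, so
$D_r u_\ka \in pL$.  Hence multiplication by $u_\ka$ commutes with
each $D_r$ on $L/pL$.  In particular it preserves $L'$, and the result
follows from Lemma \re{v}. \fp

\section{The mapping torus of a translation}
\label{torus}

The translation $g$ is the monodromy of the fibration $s: X_m \to A$
around the loop $N\ell$.  So a homology class fixed by $g$ can be
carried around this loop to sweep out a class one dimension higher,
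and the congruence can be tested on that.

\begin{stmt}{Proposition}
\label{wang}
Let $V \in H^d(X_m)$ satisfy $D_3 V \in L'$.  If $g$ fixes a class
$z \in H_d(Y_m,\Z/p)$, then $\langle V, i_* z \rangle = 0$ in $\Z/p$.
\end{stmt}

\pf Let $W$ be the mapping torus obtained from $Y_m \times [0,1]$ by
identifying $(\xi,1)$ with $(g+\xi,0)$.  Let $\gamma \in H^1(W)$ be
the pullback of the generator of $H^1(S^1)$.  Define
$\varphi: W \to X_m$ by
$$\varphi(\xi,u) = uN\ell/m + \xi.$$
This restricts to $i$ on the fiber $u=0$, and
$s\varphi(\xi,u) = uN\ell$.  Therefore
$$\varphi^* s^* \al_1 = \varphi^* s^* \al_2 = 0, \qquad
\varphi^* s^* \al_3 = N\gamma.$$
Pulling back the hypothesis on $V$ now shows that
$N \gamma \cup \varphi^* V$ is divisible by $p$.  Since $N$ is prime
to $p$, the class $\gamma \cup \varphi^* V$ vanishes in
$H^{d+1}(W,\Z/p)$.

On the other hand, there is the Wang exact sequence
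$$H_{d+1}(W,\Z/p) \longrightarrow H_d(Y_m,\Z/p)
\xrightarrow{\ g_* - 1\ } H_d(Y_m,\Z/p),$$
whose first map is intersection with the fiber.  Since $z$ is fixed,
it is the image of some class $w$.  Then
$$\langle V, i_* z \rangle =
\pm \langle \gamma \cup \varphi^* V, w \rangle = 0.$$
\fp

\section{Calculation of the torsion}
\label{calc}

All that is left is an intersection number, which may be computed with
rational coefficients.

\begin{stmt}{Lemma}
\label{matrix}
Let $\ka$ and $\ka'$ be admissible.  Then
$\langle V_{\ka'}, i_* z_\ka \rangle = 0$ if $\ka' \neq \ka$, while
$$\langle V_\ka, i_* z_\ka \rangle = \pm j^2 \, |\Aut \ka|.$$
The latter number is prime to $p$.
\end{stmt}

\pf Expand in power sums, writing $e_p = \sum_\mu c_\mu \pi_\mu$,
where $\mu$ runs over the partitions of $p$.  Then
$e_p^{(j)} = \sum_\mu c_\mu \pi_{j\mu}$, and $c_{(1^p)} = 1/p!$.

Substitute these into \re{z}, and use Lemma \re{split} to separate the
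parts of $\mu$ or $j\mu$.  Each term then takes the following form.
There is a sequence $\la$, and a compact submanifold $Q \subset A^h$
on which the $F$-coordinates are constant and distinct.  The term is a
multiple of the class of the bundle with fiber $\prod B_{\la_a}$ over
$Q$.  In $X_m$, this class is $\Phi_\la([Q])$.  The sequences which
occur are
$$(\mu, jp, \ka_2, \dots, \ka_l) \qquad \text{and} \qquad
(p, j\mu, \ka_2, \dots, \ka_l).$$

Now
$$V_{\ka'} = \frac{1}{\prod \ka'_a} \,
\Phi_{(1^p,\ka')}(\om_p \otimes 1),$$
so it pairs to zero with every term whose sequence is not a
rearrangement of $(1^p,\ka')$.  A sequence of the second kind has no
entry equal to $1$, because $j > 1$.  A sequence of the first kind has
$p$ entries equal to $1$ only if $\mu = (1^p)$.  So at most one term
contributes, and it does so only if $\ka' = \ka$.

That term has coefficient $j^2/p!$.  Its submanifold $Q$ is the
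product of a translate of $P \subset A^p$ with a point of $A^l$.  Since
no part of $\ka$ equals $1$, the group $\Aut(1^p,\ka)$ is the product
of $\Aut\ka$ with the symmetric group on $p$ letters.  By \re{one},
each of its elements contributes $1$ to the sum in \re{pair}.  Hence
$$\langle V_\ka, i_* z_\ka \rangle =
\frac{j^2}{p!} \cdot \frac{1}{\prod \ka_a} \cdot
\prod_a (-1)^{\ka_a - 1} \ka_a \cdot p! \, |\Aut \ka|
= \pm j^2 \, |\Aut \ka|.$$
Finally, $|\Aut \ka|$ is the product of the factorials of the
multiplicities of the parts, and these multiplicities are less than
$p$. \fp

\begin{stmt}{Theorem}
\label{main}
Let $K$ be a manifold deformation equivalent to $K_n(A)$.  Let $p$ be
a prime dividing $n+1$, and put $k = (n+1)/p - 1$.  Let $r_l$ be the
number of partitions of $k$ into $l$ parts such that every part occurs
fewer than $p$ times and some part is greater than $1$ and prime to
$p$.  Then each of the groups
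$$H^{2n+2l}(K,\Z) \qquad \text{and} \qquad H^{2n-2l+1}(K,\Z)$$
has a direct summand isomorphic to $(\Z/p)^{r_l}$.  When
$K = K_n(E \times F)$, the first summand is generated by the classes
of algebraic cycles.
\end{stmt}

\pf We may take $K = Y_m$, where $m = n+1$.  Multiplying the parts by
$p$ identifies the partitions in the statement with the admissible
partitions having $l$ parts.  The corresponding classes $\tau_\ka$ lie
in the group
$$H = H_{2n-2l}(K) \cong H^{2n+2l}(K).$$
By Proposition \re{killed}, they are algebraic and killed by $p$.

We claim that their images in $H/pH$ are linearly independent.
Suppose that $\sum n_\ka \tau_\ka \in pH$.  Then the reduction modulo
$p$ of $z = \sum n_\ka z_\ka$ is fixed by $g$.  By Propositions
\re{syz} and \re{wang}, $\langle V_\ka, i_* z \rangle$ is divisible by
$p$ for every $\ka$.  By Lemma \re{matrix}, so is every $n_\ka$.  This
proves the claim.

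The $\tau_\ka$ therefore generate a subgroup $(\Z/p)^{r_l}$ which
injects into $H/pH$.  Any linear projection of $H/pH$ onto its image
gives a retraction of $H$ onto this subgroup, so it is a direct
summand.

The statement in odd degree follows from the universal coefficient
theorem, by which the torsion subgroups of $H^{2n-2l+1}(K)$ and
$H_{2n-2l}(K)$ are isomorphic. \fp

For example, the partition $(3)$ gives a summand $\Z/2$ in $H^{13}$
and $H^{16}$ of $K_7$.  The partition $(2)$ gives a summand $\Z/3$ in
$H^{15}$ and $H^{18}$ of $K_8$.  In general we have the following.

\begin{stmt}{Corollary}
\label{growth}
{\rm (i)} If $n+1$ is composite and at least $8$, then
$K_n(E \times F)$ carries an algebraic cycle whose cohomology class is
nonzero and of finite order.
{\rm (ii)} If $p$ divides $n+1$ and $k = (n+1)/p - 1 \geq 16$, then
the classes of such cycles generate a group containing $(\Z/p)^r$,
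where $r = 2^{\lfloor \sqrt k \rfloor - 3}$.
\end{stmt}

\pf For (i), let $p$ be the least prime dividing $n+1$.  Then
$k \geq 3$ if $p = 2$, and $k \geq 2$ if $p$ is odd.  Use the
partition $(k)$ if $k$ is prime to $p$, and the partition $(k-1,1)$ if
it is not.

For (ii), let $b = \lfloor \sqrt k \rfloor$.  Let $j = 3$ if $p = 2$,
and $j = 2$ otherwise.  Take as parts $j$, the elements of an
arbitrary subset of $\{4,\dots,b\}$, and whatever remains of $k$.
This last part is at least $b^2 + 3 - b(b+1)/2$, which exceeds $b$.
So we obtain $2^{b-3}$ different partitions, each with distinct parts
and each containing $j$. \fp

The results of Markman and Totaro rest on a K\"unneth decomposition of
the diagonal over the integers.  Our classes show that nothing of the
sort can exist here.

\begin{stmt}{Corollary}
Suppose that $n+1$ is composite and at least $8$, and let $K$ be a
projective manifold deformation equivalent to $K_n(A)$.  Then the
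class of the diagonal of $K$ is not in the image of
$H^*(K) \otimes H^*(K)$.  Moreover, the integral Chow motive of $K$ is
not a direct summand of any sum of Tate twists of motives of abelian
varieties and of Hilbert schemes of abelian or K3 surfaces.
\end{stmt}

\pf Suppose the class of the diagonal were $\sum x_a \otimes y_a$.
Then every class $c$ would equal
$\sum \pm \bigl(\int_K c \cup x_a\bigr) \, y_a$, and so would vanish
if it had finite order.  This contradicts Corollary \re{growth}.  The
second statement holds because all the varieties listed have
torsion-free cohomology. \fp

Every class constructed here has prime order, even when $n+1$ is
divisible by a high power of $p$.  We do not know whether this is a
feature of the construction or of the varieties.  That is, we do not
know whether the cohomology of a generalized Kummer variety can
contain an element of order $p^2$.

\end{document}
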